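\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tS}{\tilde{S}}
\newcommand{\hT}{\hat{T}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\title{How to Decide Whether a General K3 Surface is a Triple Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a very general K3 surface of genus $g$ has degree of irrationality~3 if and only if $g\in\{3,4,6\}$, and that the degree is exactly~4 for $g=5$ and for $7\le g\le 14$.
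The main tool is a minimal model program directed by the branching curve of a triple cover.
\end{abstract}

\section*{Introduction}

We solve the following problem: for which $g$ does a very general complex polarized K3 surface $S$ of genus $g$ have a rational map $S\dashrightarrow\PP^2$ of degree three? We show that there is no such map if $g=5$ or $g\ge 7$. In particular, there is none on a very general intersection of three quadrics in $\PP^5$.

The problem comes from the study of the {\em degree of irrationality} $\irr(S)$, the least degree of a dominant rational map $S\dashrightarrow\PP^2$. For varieties of general type, lower bounds come from the positivity of the canonical bundle \cite{BDELU}, but this method says nothing about K3 surfaces. It is conjectured in \cite{BDELU} that $\irr(S)$ is unbounded as $g$ grows. We do not know of a published example of a K3 surface with $\irr(S)>3$; see \cite{CM} for a survey.

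The closest earlier results are upper bounds. We have $\irr(S)=2$ for $g=2$. Projection from a point of $S$, or from a trisecant line, gives $\irr(S)=3$ for $g=3,4$. Moretti \cite{Mor} proved $\irr(S)=3$ for $g=6$. Moretti and Rojas \cite{MR} proved $\irr(S)\le 4$ for $g\le 14$. They also showed that for $g=7,8,9,11$ no map of degree three is given by sections of the primitive polarization. The remaining difficulty is that a map may be given by an arbitrarily high multiple of the polarization, with arbitrarily complicated base points. For abelian surfaces, maps of degree three are understood by the work of Martin \cite{Mar} and of Huang, Jiang and Yang \cite{HJY}. Their obstruction relies on the group law.

We study the map through its branching curve. After a suitable birational change of the target, the number of base points is determined by the class of this curve. A minimal model program then shows that the target has Picard number at most~3 and that there are at most four base points. This leaves a short list of numerical types. In each of them we show that the K3 surface depends on at most 18 parameters, whereas the moduli space has dimension~19. We use Miranda's description of triple covers \cite{Mir} throughout. Adjunction on the source has been used to classify triple planes with $p_g=q=0$ in \cite{FPV}; here we apply it on the target.

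The paper has five sections. Section~1 states the result and sets up the numerical invariants. Section~2 reduces the problem to the list of numerical types. In Section~3, we bound the space of deformations of a cover, and in Section~4 we evaluate the bound for each type. Section~5 assembles the proof.

\section{K3 Triple Planes and their Branching Curves}

We work over $\CC$. A K3 surface of genus $g$ is a K3 surface $S$ with a primitive ample class $L$ such that $L^2=2g-2$. The goal is the following theorem.

\begin{theorem} \label{thm:main}
Let $S$ be a very general K3 surface of genus $g\ge 2$. Then $\irr(S)=3$ if and only if $g\in\{3,4,6\}$. We have $\irr(S)=4$ for $g=5$ and for $7\le g\le 14$, and $\irr(S)\ge 4$ for $g\ge 15$. For $g\ge 64$, the inequality $\irr(S)\ge 4$ holds for every K3 surface of genus $g$ and Picard number one.
\end{theorem}

Put $t:=g-1$. Until the end of Section~4, we assume that $\Pic(S)=\ZZ L$, that $t=4$ or $t\ge 6$, and that a map $S\dashrightarrow\PP^2$ of degree three is given. If $t=4$, we also assume that all rational curves in $|L|$ are nodal; this holds for general $S$ by \cite{Chen}. The group of birational automorphisms of $S$ is $\Aut(S)$, and it is trivial whenever $\Pic(S)=\ZZ L$ and $L^2>2$ \cite[Chapter~15]{Huy}.

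Every smooth projective surface $S'$ birational to $S$ is the blowup of $S$ at points $p_1,\dots,p_n$, possibly infinitely near. Let $E_1,\dots,E_n$ be the total transforms of their exceptional curves, so that $K_{S'}=\sum E_i$. A curve on a birational model of $S$ is called {\em exceptional} if it maps to a point of $S$. If $D=aL-\sum m_iE_i$ is nef, or is an irreducible curve that is not exceptional, then
\begin{equation} \label{eq:mult}
 m_i\ge 0,\qquad \sum m_i=K_{S'}\cdot D,\qquad 2ta^2=D^2+\sum m_i^2 ,
\end{equation}
and $m_j\le m_i$ whenever $p_j$ is infinitely near to $p_i$.

A {\em model} is a smooth projective surface $Q$ with function field $\CC(\PP^2)$ whose normalization $T$ in $\CC(S)$ maps regularly to $S$. Models exist: it suffices to resolve the map from $\PP^2$ to the third symmetric power of $S$ that sends a point to its fibre. {\em We fix a model $Q$ with least Picard number $\rho$}, and we write $K:=K_Q$. Then $K^2=10-\rho$.

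\begin{lemma} \label{lem:min}
The preimage in $T$ of a $(-1)$-curve of $Q$ contains a curve that is not exceptional.
\end{lemma}

\begin{proof}
Otherwise, contract the $(-1)$-curve, and let $T'$ be the normalization of the resulting surface in $\CC(S)$. The morphism $T\to S$ is constant on the fibres of $T\to T'$, so it factors through $T'$. This contradicts the minimality of $\rho$.
\end{proof}

The map $T\to Q$ is finite and flat. We recall its description from \cite{Mir,CE}. The direct image of $\cO_T$ is $\cO_Q\oplus\cE^\vee$, where $\cE$ is a vector bundle of rank two. Put $\delta:=\det\cE$. The {\em branching curve} $B$ belongs to $|2\delta|$. Its components have multiplicity~1 where the ramification is simple and multiplicity~2 where it is total. The cover is determined by a cubic form $c\in H^0(\Sym^3\cE\otimes\delta^{-1})$ with finitely many zeroes on $Q$. Let $X:=\PP(\cE)$, and let $\xi$ be the tautological class, with direct image $\cE$. Then $c$ defines an integral surface $\hT\in|3\xi-\delta|$ in $X$, which is isomorphic to $T$ away from the zeroes of $c$. By adjunction, $K_{\hT}=\xi+K$.

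\begin{lemma} \label{lem:can}
The surface $\hT$ is normal and has canonical singularities.
\end{lemma}

\begin{proof}
Let $\nu:S'\to\hT$ be a resolution that also dominates $T$. Since $T$ has a birational morphism to a smooth surface, its singularities are rational. Hence $\omega_{S'}$ and $\omega_T$ have the same direct image on $Q$, which is locally free. This sheaf is contained in the torsion free direct image of $\omega_{\hT}$ and agrees with it outside a finite set, so the two are equal. The sheaf $\omega_{\hT}$ is globally generated relative to $Q$. Therefore $\nu_*\omega_{S'}=\omega_{\hT}$, which is the assertion.
\end{proof}

Let $\tS$ be the minimal resolution of $\hT$, with its map $\varphi:\tS\to Q$. From now on, $n$ and $E_1,\dots,E_n$ refer to $\tS$. We put $Z:=K_{\tS}=\sum E_i$ and $e_i:=\varphi_*E_i$. A curve on $\tS$ is {\em vertical} if $\varphi$ contracts it, and {\em horizontal} otherwise. Vertical curves are exceptional, because $T$ maps regularly to $S$. Every $(-1)$-curve is horizontal, because $Z=\xi+\varphi^*K$ is nonnegative on vertical curves.

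We need four classes on $Q$:
\[ P:=\delta+2K,\qquad M:=\delta+\tfrac52K,\qquad N:=\delta+3K,\qquad \Xi:=2\delta+3K . \]
By the Hurwitz formula, $\Xi=\varphi_*Z=\sum e_i$.

\begin{prop} \label{prop:n}
We have $n=3-\frac12P\cdot N=3+\frac18K^2-\frac12M^2$.
\end{prop}

\begin{proof}
From $\chi(\cO_T)=2$ we get $\chi(\cE^\vee)=1$. By Riemann--Roch, this means
\begin{equation} \label{eq:c2}
 c_2(\cE)=1+\tfrac12(\delta^2+K\cdot\delta).
\end{equation}
On $X$, we compute $-n=Z^2=(\xi+K)^2(3\xi-\delta)=2\delta^2+4K\cdot\delta+3K^2-3c_2(\cE)$. Substituting \eqref{eq:c2} gives the first formula. The second follows from $P\cdot N=M^2-\frac14K^2$.
\end{proof}

Since $n+1=\rho(\tS)\ge\rho$, the proposition bounds $\rho$ as soon as we have a lower bound for $M^2$. We obtain such a bound in the next section.

\section{Reduction to a Finite List}

\subsection{The Picard Number of the Model}

\begin{lemma} \label{lem:ruling}
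If $F$ is the fibre class of a $\PP^1$-fibration on $Q$, then $\delta\cdot F\ge 6$, that is, $M\cdot F\ge 1$.
\end{lemma}

\begin{proof}
Write $\varphi^*F=aL-\sum m_iE_i$, where $a\ge1$. If $\delta\cdot F\le5$, then \eqref{eq:mult} gives $\sum m_i=2\delta\cdot F-6\le 4$ and $\sum m_i^2=2ta^2\ge 8$. So the nonzero $m_i$ are $(4)$, $(3,1)$ or $(2,2)$. The case $(3,1)$ gives $t=5$, which is excluded. In the other two cases, $\varphi^*F$ has even intersection with every class. But $\varphi^*F\cdot\varphi^*\sigma=3$ for a section $\sigma$ of the fibration.
\end{proof}

On normal surfaces we use Mumford's pullback and intersection numbers. For a birational morphism $\pi:Q\to Q^\circ$, we write $D^\circ:=\pi_*D$.

\begin{lemma} \label{lem:step}
Let $\pi:Q\to Q^\circ$ be a birational morphism to a normal projective surface that contracts no $(-1)$-curve. Let $\Gamma\subset Q$ be an irreducible curve with $(\Gamma^\circ)^2<0$ and $M^\circ\cdot\Gamma^\circ<0$. Then all curves over $\Gamma$ are exceptional. In particular, $\Gamma$ is not a $(-1)$-curve.
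\end{lemma}

\begin{proof}
Since $\pi$ is a minimal resolution, $\pi^*K^\circ-K$ is effective. Hence $K^\circ\cdot\Gamma^\circ\ge K\cdot\Gamma\ge-1$, because $\Gamma^2<0$. Let $T^\circ$ be the normalization of $Q^\circ$ in $\CC(S)$. Write the pullback of $\Gamma^\circ$ as $\sum k_jC_j$, and let $f_j$ be the degree of $C_j$ over $\Gamma^\circ$, so that $\sum k_jf_j=3$. Each $C_j$ meets this pullback negatively, so $C_j^2<0$.

Let $C_j'$ be the strict transform of $C_j$ on the minimal resolution $S'$ of $T^\circ$, and put $\kappa_j:=K_{S'}\cdot C_j'$. Then $(C_j')^2<0$ and $-1\le\kappa_j\le K_{T^\circ}\cdot C_j$. The Hurwitz formula gives
\[ \sum k_j\kappa_j\le\Xi^\circ\cdot\Gamma^\circ=2(M^\circ-K^\circ)\cdot\Gamma^\circ<-2K\cdot\Gamma\le 2 . \]
Consequently $k_j\kappa_j<-2K\cdot\Gamma+3-k_jf_j$ for each $j$. So $\kappa_j\le 3$, and equality requires that $f_j=1$ and that $\Gamma$ is a $(-1)$-curve.

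Suppose that $C_j'$ is not exceptional. By \eqref{eq:mult}, we have $8\le 2ta^2\le\kappa_j^2-1\le 8$. Hence $t=4$, and the image of $C_j'$ in $S$ is a rational curve in $|L|$ with a triple point. This contradicts our assumption on $S$. The last assertion follows from Lemma~\ref{lem:min}.
\end{proof}

In particular, taking $Q^\circ=Q$, every $(-1)$-curve $\Gamma\subset Q$ has $\delta\cdot\Gamma\ge3$, that is, $M\cdot\Gamma\ge\frac12$. We call a smooth rational $(-2)$-curve $\Gamma\subset Q$ {\em special} if $\delta\cdot\Gamma<0$.

\begin{lemma} \label{lem:neg}
Let $\Gamma\subset Q$ be an irreducible curve with $\Gamma^2<0$ and $M\cdot\Gamma<0$. Then one of the following holds.
\begin{enumerate}[(i)]
\item $\Gamma$ is special, $M\cdot\Gamma=\delta\cdot\Gamma=-1$, $\Gamma$ meets at most one other special curve, and $\varphi^*\Gamma$ has at least two irreducible components.
\item $\Gamma^2=-3$, $M\cdot\Gamma=-\frac12$, and $\Gamma$ is a connected component of $B$.
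\end{enumerate}
\end{lemma}

\begin{proof}
Put $k:=-\Gamma^2$. The multiplicities in $B$ are at most~2, so $\delta\cdot\Gamma\ge-k$. Equality holds only if $\Gamma$ has multiplicity~2 and meets no other component of $B$. If $\Gamma$ has positive arithmetic genus, then $K\cdot\Gamma\ge k$ and $M\cdot\Gamma>0$. So $\Gamma$ is smooth and rational, $k\ge2$, and $M\cdot\Gamma\ge\frac12(3k-10)$. This leaves $k=2,3$, and $k=3$ gives (ii).

Let $k=2$. The complement of $\Gamma$ in a tubular neighbourhood has fundamental group $\ZZ/2$, so it has no unramified cover with monodromy of order~3. Hence $\delta\cdot\Gamma\ne-2$, and so $\delta\cdot\Gamma=-1$. The rest of $B$ therefore has intersection number $0$ with $\Gamma$ if $\Gamma$ has multiplicity~1, and $2$ if $\Gamma$ has multiplicity~2. Thus $\Gamma$ meets at most one other special curve. Finally, if $\varphi^*\Gamma=rC$ with $C$ irreducible, then $r^2C^2=-6$ and $r=1$. This is impossible for a component of $B$.
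\end{proof}

\begin{prop} \label{prop:rho}
We have $\rho\le 3$ and $n\ge\rho$. If $Q$ contains a special curve, then $n\ge\rho+1$.
\end{prop}

\begin{proof}
We have $\frac25M\equiv K+\frac15B$, and the coefficients of $\frac15B$ lie in $[0,1]$. For a $\QQ$-factorial projective surface with such a boundary, the minimal model program can be run with no assumption on the singularities of the pair \cite[Theorem~3.3]{Fuj}. It contracts, one at a time, curves with negative square on which the image of $M$ is negative. It ends with a morphism $\pi:Q\to Q^\circ$ such that $M^\circ$ is nef, or $\rho(Q^\circ)=1$, or $M^\circ$ is negative on the fibres of a $\PP^1$-fibration. Lemma~\ref{lem:ruling} excludes the last case, so $(M^\circ)^2\ge0$. If there is a special curve, we contract one in the first step. By Lemma~\ref{lem:step} and induction, $\pi$ contracts no $(-1)$-curve, and all curves over the contracted curves are exceptional.

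The divisor $G:=M-\pi^*M^\circ$ is effective, because every step is $M$-negative. Since $K-\pi^*K^\circ\le0$, we also have $G\le\frac12B$. Let $s$ and $s'$ be the numbers of contracted curves of types (i) and (ii) in Lemma~\ref{lem:neg}. A curve of type (i) has coefficient at most~1 in $G$. A curve $\Gamma$ of type (ii) has coefficient $\frac16$, because $G\cdot\Gamma=-\frac12$. Hence $M^2=(M^\circ)^2+M\cdot G\ge(M^\circ)^2-s-\frac{s'}{12}$. Since $s'\le\rho-1$, Proposition~\ref{prop:n} gives
\begin{equation} \label{eq:upper}
 n\le 3+\frac{10-\rho}{8}-\frac{(M^\circ)^2}{2}+\frac s2+\frac{\rho-1}{24} .
\end{equation}

Let $U\subset\NS(\tS)_\QQ$ be spanned by the curves that map to points of $Q^\circ$. These curves are linearly independent. Choose one horizontal curve over each curve contracted by $\pi$. By Lemma~\ref{lem:neg}(i), the preimage of each special curve contains a further curve, and such a further curve belongs to at most two special curves. So $\dim U\ge\rho-\rho(Q^\circ)+\frac s2$. The orthogonal sum
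\[ W:=\varphi^*\pi^*\NS(Q^\circ)_\QQ\oplus U \]
therefore has dimension at least $\rho+\frac s2$.

We claim that $W\ne\NS(\tS)_\QQ$. Suppose otherwise. As $L$ is orthogonal to $U$, we have $L=\varphi^*\pi^*D$ for a nef class $D$. From $L\cdot Z=0$ we get $\Xi^\circ\cdot D=0$. Moreover $\delta^\circ\cdot D>0$. Indeed, otherwise all curves over $B$ are exceptional, and the Galois closure of the cover is unramified over the complement of a finite set in $S$. This complement is simply connected, so the cover is Galois, contrary to $\Aut(S)=1$.

Now $M=\frac56\Xi-\frac23\delta$ shows that $M^\circ$ is not nef. So $\rho(Q^\circ)=1$, $\Xi^\circ\equiv0$ and $M^\circ\equiv K^\circ$. Hence $(M^\circ)^2\ge K^2=10-\rho$. Inserting this and $n+1\ge\rho+\frac s2$ into \eqref{eq:upper}, we obtain $14\rho\le5$. This is absurd, and the claim follows.

The claim gives $n\ge\rho+\frac s2$. Together with \eqref{eq:upper} and $(M^\circ)^2\ge0$, this yields $26\rho\le101$.
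\end{proof}

\subsection{The Numerical Types}

If $\rho=2$, then $Q$ is a Hirzebruch surface $\FF_k$, with fibre class $F$ and a section $\sigma$ with $\sigma^2=-k$. If $\rho=3$, then $Q$ is the blowup of some $\FF_k$, $k\ge1$, at a point outside $\sigma$. In both cases we say that $Q$ is {\em ruled}. The only possible curves with negative square are $\sigma$ and, for $\rho=3$, the two components $\varepsilon,\varepsilon'$ of the singular fibre; we choose $\varepsilon$ disjoint from $\sigma$. If $Q=\PP^2$, we write $h$ for the class of a line and $H:=\varphi^*h$.

\begin{prop} \label{prop:list}
One of the following holds, for a suitable choice of the ruling if $Q=\FF_0$.
\begin{enumerate}[(a)]
\item $Q$ is ruled, $k\le3$, $N=0$ and $n=3$.
\item $Q$ is ruled, $k=2$, $N=-F$ and $n=4$.
\item $Q=\PP^2$, $\delta=dh$, and $(d,n)$ is $(8,4)$, $(9,3)$ or $(10,1)$.
\end{enumerate}
In all cases, $t\le62$.
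\end{prop}

\begin{proof}
Let $Q=\PP^2$, and write $H=aL-\sum m_iE_i$. Each $E_i$ contains a $(-1)$-curve, which is horizontal. So \eqref{eq:mult} gives
\begin{equation} \label{eq:plane}
 m_i\ge1,\qquad \sum m_i=2d-9,\qquad 2ta^2=3+\sum m_i^2 .
\end{equation}
The number $n=3-\frac12(d-6)(d-9)$ is positive only for $d=5,\dots,10$, where its values are $1,3,4,4,3,1$. For $d=5,6,7$ we get $2ta^2=4,6,10$, contrary to the assumption on $t$. For $d=8,9,10$ we get $2t\le22,54,124$.

Let $Q$ be ruled. Put $p:=M\cdot F$ and $y:=M\cdot\sigma$. Put $x:=M\cdot\varepsilon$ if $\rho=3$, and $x:=0$ if $\rho=2$. Then $p$ is a positive integer, and
\[ M^2=pu+p^2-x^2,\qquad\text{where } u:=2y+(k-1)p . \]
By Propositions~\ref{prop:n} and~\ref{prop:rho}, we have $M^2\le4$ if $\rho=2$ and $M^2\le\frac74$ if $\rho=3$. Both bounds drop by~2 if $\sigma$ is special.

We show that $p=1$. If $k=0$, then $y\ge1$ and $2py\le4$, so $p=1$ for one of the two rulings. Let $k\ge1$ and $p\ge2$. We know that $y\ge\frac12$ for $k=1$, $y\ge-1$ for $k=2$, and $y\ge\frac12(3k-10)$ for $k\ge3$. Hence $u\ge0$, and $u>0$ unless $\sigma$ is special. Also, $p^2-x^2\ge4$ if $\rho=2$. If $\rho=3$, then $\frac12\le x\le p-\frac12$, so $p^2-x^2\ge\frac74$. This contradicts the bounds on $M^2$.

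So $\delta\cdot F=6$, and $\delta\cdot\varepsilon=\delta\cdot\varepsilon'=3$ if $\rho=3$. It follows that $N=jF$, where $j=y+\frac12(k-2)$, and that $n=3-j$. From $n\ge\rho$ and the bounds on $y$, we get (a), (b), or $j=1$ and $\rho=2$. In all three cases $\varphi^*F=aL-\sum m_iE_i$ satisfies
\begin{equation} \label{eq:ruled}
 \sum m_i=6,\qquad \sum m_i^2=2ta^2,
\end{equation}
so $t\le18$.

It remains to exclude $j=1$. Here $n=2$ and $\Xi^2=(2F-3K)^2=96$. The Gram determinant of $\varphi^*F,\varphi^*\sigma,Z$ is $-9(Z^2-\frac13\Xi^2)=306$. This is $2t$ times a square, so $17$ divides $t$. But \eqref{eq:ruled} gives $2ta^2\in\{18,20,26,36\}$.
\end{proof}

\section{Deformations of the Cover}

The derivative of $c$ along the fibres of $X\to Q$ is a section of $\cO_{\hT}(\xi)$. Let $R$ be its divisor on $\tS$. The horizontal components of $R$ are the curves along which $\varphi$ is ramified. Let $\Lambda$ be the pullback to $\tS$ of the normal bundle of $\hT$. As classes,
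\[ R=Z-\varphi^*K,\qquad \Lambda=3\xi-\varphi^*\delta=3Z-\varphi^*N,\qquad \Lambda-R=2\xi-\varphi^*\delta=2Z-\varphi^*P . \]
We define
\[ \mu:=h^0(R,\Lambda|_R)-\dim\Aut(Q) . \]

\begin{lemma} \label{lem:19}
If $S$ is very general, then $\mu\ge19$.
\end{lemma}

\begin{proof}
The first order deformations of the pair $(\cE,c)$ on the fixed surface $Q$ form the first hypercohomology group of the complex $\End\cE\to\Sym^3\cE\otimes\delta^{-1}$ given by the action on $c$. The identity is sent to $c$, so we may pass to the complex
\[ \End_0\cE\to(\Sym^3\cE\otimes\delta^{-1})/\cO_Q\,c . \]
By the ideal sequence of $\hT\subset X$ and Lemma~\ref{lem:can}, its terms are the direct images of $\cO_{\tS}(\Lambda-R)$ and $\cO_{\tS}(\Lambda)$, and the higher direct images vanish. A traceless endomorphism acts as a vector field along the fibres of $X$, so the map is multiplication by the equation of $R$. Hence the space of first order deformations is $H^0(R,\Lambda|_R)$.

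For each of the finitely many surfaces $Q$ in Proposition~\ref{prop:list}, the pairs $(\cE,c)$ that give a K3 surface of genus $g$ are parametrized by countably many irreducible varieties, each with a morphism to the 19-dimensional moduli space. If $S$ is very general, then our pair belongs to a family for which this morphism is dominant. Move the family by the identity component of $\Aut(Q)$; this does not change the K3 surfaces. The stabilizer of the isomorphism class of a cover is finite, because its elements lift to the K3 surface, which has no vector fields. So our pair lies in an irreducible family with at least $19+\dim\Aut(Q)$ moduli.
\end{proof}

The curves $E_i$ obstruct deformations of $\cE$. The next proposition measures this.

\begin{prop} \label{prop:bound}
Let $I\subset\{1,\dots,n\}$ and $Y:=\sum_{i\in I}E_i$. If no horizontal component of $Y$ is contained in $R$, then
\[ h^0(R,\Lambda|_R)\le h^0(\Lambda)+(\delta^2+2K\cdot\delta+1)-\sum_{i\in I}(N\cdot e_i+2)+h^0(\varphi^*P-Z+Y) . \]
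\end{prop}

\begin{proof}
Let $\beta$ be the rank of $H^1(\Lambda-R)\to H^1(\Lambda)$, and put $D:=Z-\Lambda+R=\varphi^*P-Z$. By \eqref{eq:c2}, we have $-\chi(\Lambda-R)=-\chi(\End_0\cE)=\delta^2+2K\cdot\delta+1$. Serre duality gives $h^2(\Lambda-R)=h^0(D)$. Therefore
\[ h^0(R,\Lambda|_R)=h^0(\Lambda)+(\delta^2+2K\cdot\delta+1)+h^0(D)-\beta . \]
Also by Serre duality, $\beta$ is the rank of $H^1(Z-\Lambda)\to H^1(D)$. Multiplication by the equation of $R$ gives a commutative diagram whose rows are connecting homomorphisms:
\[ \begin{matrix}
 V:=H^0(Y,Z-\Lambda+Y)&\longrightarrow&H^1(Z-\Lambda)\\
 \big\downarrow& &\big\downarrow\\
 H^0(Y,D+Y)&\longrightarrow&H^1(D).
\end{matrix} \]
By Riemann--Roch on $Y$, we have $\dim V\ge\sum_{i\in I}(N\cdot e_i+2)$. The kernel of the bottom map has dimension $h^0(D+Y)-h^0(D)$. So it suffices to show that the left map is injective.

An element of its kernel vanishes on the horizontal part of $Y$. It therefore belongs to $H^0(Y_v,Z-\Lambda+Y_v)$, where $Y_v$ is the vertical part of $Y$. This space is dual to $H^1(Y_v,\Lambda)$. The line bundle $\Lambda=3\xi-\varphi^*\delta$ is globally generated on $Y_v$, and $H^1(\cO_{Y_v})=0$ because $Y_v$ is exceptional. So $H^1(Y_v,\Lambda)=0$.
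\end{proof}

Two more lemmas serve to check the hypothesis and to control the last term.

\begin{lemma} \label{lem:ram}
Let $C\subset R$ be a horizontal smooth rational curve, with image $e\subset Q$.
\begin{enumerate}[(i)]
\item If $Q=\PP^2$, then $N\cdot e<3Z\cdot C$.
\item If $Q$ is ruled and $C$ is a $(-1)$-curve, then $P\cdot e<0$ or $N\cdot e\le-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\varphi$ has degree three and is ramified along $C$, the map $C\to e$ is birational. The kernel of $d\varphi$ on $T_{\tS}|_C$ is a line bundle. It maps nontrivially to the pullback of $T_{X/Q}$, because $\tS\to X$ is an immersion at a general point of $C$. So its degree is at most $(2Z-\varphi^*P)\cdot C$. The image of $d\varphi$ is therefore a line bundle $\mathcal I\subset\varphi^*T_Q|_C$, tangent to $e$, with
\[ \deg\mathcal I\ge P\cdot e-3Z\cdot C . \]
If $T_Q$ is globally generated at a general point of $e$, then $\deg\mathcal I\le-K\cdot e$, and so $N\cdot e\le3Z\cdot C$. The inequality is strict for $\PP^2$, whose tangent bundle is ample. If $Q$ is ruled, then $\Aut(Q)$ is transitive outside the curves with negative square, so only these curves remain. They are smooth and rational. For them $\deg\mathcal I\le2$, and hence $P\cdot e\le-1$.
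\end{proof}

\begin{lemma} \label{lem:sec}
Every section of $\varphi^*P$ is the pullback of some $q\in H^0(Q,P)$. If $q\ne0$ and $\varphi^*q$ vanishes on a divisor $Z'$ with $0\le Z'\le Z$, then $\mathrm{div}(q)-\varphi_*Z'$ is effective, except possibly along $\sigma$ when $Q$ is ruled and $k\ge2$.
\end{lemma}

\begin{proof}
We have $h^0(\cE\otimes K)=p_g(S)=1$ and $h^0(-K)\ge2$. So $\cE^\vee\otimes P=\cE\otimes K^2$ has no nonzero sections, which proves the first statement.

Let $\omega$ generate $H^0(\cE\otimes K)=H^0(X,\xi+K)$. Its divisor on $\tS$ is $Z$. If $\omega$ vanishes along a curve of $Q$, then the preimage of this curve is exceptional. The curve then has negative square, and by Lemma~\ref{lem:min} it is $\sigma$, with $k\ge2$.

Over a general point of any other curve $e$, the divisor of $\omega$ in $X$ is a section of $X\to Q$. So at most one component $C$ of $Z$ dominates $e$, and $C\to e$ is birational. If $\varphi$ is unramified along $C$, the assertion along $e$ is clear. Otherwise, $\hT$ is tangent to the fibres along $C$, hence transversal to the section. Then $C$ has multiplicity one in $Z$, and the assertion is clear again.
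\end{proof}

\begin{example} \rm
The types $Q=\PP^2$ with $d=5,6,7$ were discarded only because of the assumption on $t$. They correspond to $g=3,4,6$, with multiplicities $(1)$, $(1,1,1)$ and $(2,1,1,1)$. Here $h^0(\Lambda)=33,29,21$. With $I=\emptyset$, the bound of Proposition~\ref{prop:bound} reads $\mu\le21,22,21$. This is consistent with the known maps of degree three in these genera.
\end{example}

\section{Counting Parameters}

This section proves the following proposition, one type at a time.

\begin{prop} \label{prop:18}
In all cases of Proposition~\ref{prop:list}, we have $\mu\le18$.
\end{prop}

We will use a simple estimate twice. Let $L-\sum m_iE_i$ be nef, and let $\Lambda=L+\sum(3-m_i)E_i$. Then
\begin{equation} \label{eq:h0}
 h^0(\Lambda)\le t+2,\qquad\text{and}\qquad h^0(\Lambda)\le t+1\ \text{ if }\max m_i=4 .
\end{equation}
Indeed, $H^0(\Lambda)$ embeds in $H^0(S,L)$, which has dimension $t+2$. The largest $m_i$ is attained at a proper point of $S$. If it is~4, then all sections of $\Lambda$ vanish at this point, whereas $|L|$ has no base points.

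\subsection{Ruled Models}

We have $\dim\Aut(Q)\ge 2K^2-10+\max(k-1,0)$. The class $A:=\sigma+kF$ is nef, with $A\cdot\sigma=0$ and $-K\cdot A=k+2$. By Lemma~\ref{lem:sec},
\begin{equation} \label{eq:A}
 h^0(\varphi^*P-Z+Y)=0\qquad\text{if}\quad P\cdot A<(\Xi-\varphi_*Y)\cdot A .
\end{equation}

\subsubsection{The Case $N=0$}

Here $P=-K$, $\delta=\Xi=-3K$ and $h^0(\Lambda)=h^0(3Z)=1$. Whenever Proposition~\ref{prop:bound} and \eqref{eq:A} apply, we get
\[ \mu\le 12+K^2-\max(k-1,0)-2|I| . \]
Recall that $K^2\le8$. If $k=3$, then $I=\emptyset$ gives $\mu\le18$.

Let $k\le2$. Since $e_1+e_2+e_3=-3K$, there is an $i$ with $e_i\cdot A\le-K\cdot A$. Passing to a $(-1)$-curve contained in $E_i$, we may assume that $E_i$ is irreducible. The class $P=-K$ is nef, so $E_i\not\subset R$ by Lemma~\ref{lem:ram}. Condition \eqref{eq:A} holds for $I=\{i\}$, and we get $\mu\le18$.

\subsubsection{The Case $N=-F$}

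Here $\sigma$ is special. By Lemma~\ref{lem:step}, its preimage is exceptional, so $\varphi^*\sigma=\sum_{i=1}^4b_iE_i$. We have $\sum b_i^2=-3\sigma^2=6$ and $\sum b_i=-\Xi\cdot\sigma=2$. After renumbering, $(b_i)=(2,1,-1,0)$. The multiplicities of $\varphi^*F$ satisfy \eqref{eq:ruled}, and $\varphi^*F\cdot\varphi^*\sigma=3$ gives $2m_1+m_2-m_3=3$. Up to order, the solutions are
\[ (2,2,1,1),\qquad(3,3,0,0),\qquad(3,2,1,0),\qquad(4,1,1,0). \]
They have $a=1$ and $t=5,9,7,9$. The first is excluded by the assumption on $t$. In the second, the intersection of $\varphi^*F$ with every class is divisible by~3. This is impossible: $\sigma$ is a component of $B$, so some curve $C$ maps birationally to $\sigma$, and $\varphi^*F\cdot C=1$.

In the last two cases, $\Lambda=3Z+\varphi^*F$ has $h^0(\Lambda)\le10$ by \eqref{eq:h0}. Let $i$ be the unique index with $m_i=0$. No point is infinitely near to $p_i$, so $E_i$ is a $(-1)$-curve. Its image $e$ is a component of a fibre, and $e_i=e$ by the proof of Lemma~\ref{lem:sec}. Thus $N\cdot e=0$ and $P\cdot e=-K\cdot e>0$, so $E_i\not\subset R$ by Lemma~\ref{lem:ram}. Condition \eqref{eq:A} holds for $I=\{i\}$, because $P\cdot A=3$, $\Xi\cdot A=10$ and $e\cdot A\le1$. Finally, $\delta^2+2K\cdot\delta+1=3K^2-7$. Proposition~\ref{prop:bound} gives
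\[ \mu\le10+(3K^2-7)-2-(2K^2-9)=10+K^2\le18 . \]

\subsection{Plane Models}

Now $Q=\PP^2$ and $\dim\Aut(Q)=8$. We have to show that $h^0(R,\Lambda|_R)\le26$. We use the multiplicities $m_i$ of $H$ from \eqref{eq:plane}.

\subsubsection{Branching Curve of Degree 16}

Here $d=8$, $N=-h$, $P=2h$ and $\delta^2+2K\cdot\delta+1=17$. The multiplicities are $(2,2,2,1)$, $(3,2,1,1)$ or $(4,1,1,1)$, with $a=1$ and $t=8,9,11$. Let $I:=\{i: m_i=1\}$. By \eqref{eq:h0}, the class $\Lambda=3Z+H$ has $h^0(\Lambda)\le9+|I|$ in all three cases.

For $i\in I$ we have $H\cdot E_i=1$. So $E_i$ has a single horizontal component, which is a $(-1)$-curve mapping to a line. By Lemma~\ref{lem:ram}, it is not contained in $R$. The curve $\varphi_*(Z-Y)$ has degree $7-|I|>2$, so $h^0(\varphi^*P-Z+Y)=0$ by Lemma~\ref{lem:sec}. Proposition~\ref{prop:bound} gives
\[ h^0(R,\Lambda|_R)\le(9+|I|)+17-|I|=26 . \]

\subsubsection{Branching Curve of Degree 18}

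Here $d=9$, $N=0$, $P=3h$, $h^0(\Lambda)=1$ and $\delta^2+2K\cdot\delta+1=28$. We may blow up the three points in an order with $m_1\ge m_2\ge m_3$; then $m_1\ge3$. Let $I:=\{2,3\}$. Every component $C$ of $Y$ is a $(-1)$-curve or a $(-2)$-curve, so $Z\cdot C\le0$. By Lemma~\ref{lem:ram}, the horizontal ones are not contained in $R$. At most one cubic contains the divisor $e_1$, so $h^0(\varphi^*P-E_1)\le1$ by Lemma~\ref{lem:sec}. Proposition~\ref{prop:bound} gives
\[ h^0(R,\Lambda|_R)\le1+28-4+1=26 . \]

\subsubsection{Branching Curve of Degree 20}

Here $d=10$, $t=62$, and there is a single exceptional curve $E=Z$. We have
\[ H=L-11E,\qquad R=E+3H=3L-32E,\qquad \Lambda=3E-H . \]
There are no vertical curves. Since $h^0(\cE(-3))=1$, the bundle $\cE^\vee(j)=\cE(j-10)$ has no nonzero sections for $j\le6$. For these $j$, every curve in $|jH|$ is a pullback from $\PP^2$.

First we show that $R$ is reduced and irreducible. By Lemma~\ref{lem:ram}, $E$ is not a component. So every component has class $\alpha L-\gamma E$ with $1\le\alpha\le3$. Its degree $124\alpha-11\gamma$ with respect to $H$ is positive, hence $\gamma\le11\alpha$. The numbers $11\alpha-\gamma$, counted with multiplicity, add up to~1. If $R$ were reducible or not reduced, then some component would lie in $|H|$ or $|2H|$. It would be a reduced pullback, so $\varphi$ would not be ramified along it, a contradiction.

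Thus $R$ maps birationally to a plane curve of degree $H\cdot R=20$. We have $R^2=92$ and $E\cdot R=32$. So $R$ has arithmetic genus $63$, and $\Lambda\cdot R=76$. Put $\ell_j:=h^0(R,(\Lambda+jH)|_R)$. Then $\ell_{-4}=0$ for degree reasons. The restriction of $\Lambda+H=3E$ to $R$ has Euler characteristic $34$, and
\[ h^1(R,3E|_R)\le h^1(3E)+h^2(3E-R)=2+h^0(3H-E)=2 . \]
The last equality holds because no cubic contains $\varphi(E)$, which has degree~11 by the proof of Lemma~\ref{lem:sec}. So $\ell_1\le36$.

We finish with Castelnuovo's method. A general line cuts out 20 distinct points on $R$. The sections of $(\Lambda+jH)|_R$ restrict to a subspace $V_j\subset\CC^{20}$ of dimension $r_j:=\ell_j-\ell_{j-1}$. If $z$ is an affine coordinate on the line, then $V_j+zV_j\subset V_{j+1}$. If $V_j\ne0$, then $V_j$ contains a vector with no zero entry, because $R$ is integral and the line is general. If moreover $zV_j\subset V_j$, then $V_j=\CC^{20}$. Consequently $r_j\le\max(r_{j+1}-1,0)$ whenever $r_{j+1}<20$.

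Suppose that $\ell_0\ge27$. Then $r_1\le9$, and so
\[ \ell_0=r_0+r_{-1}+r_{-2}+r_{-3}\le8+7+6+5=26 , \]
a contradiction. Hence $h^0(R,\Lambda|_R)=\ell_0\le26$. This completes the proof of Proposition~\ref{prop:18}.

\section{The Whole Proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A general K3 surface of genus~2 is a double plane. Let $g\ge3$, and let $S$ have Picard number one. Then $S$ is not rational and has no birational involution, so $\irr(S)\ge3$. For very general $S$ of genus $3$, $4$ or $6$, the maps recalled in the introduction show that $\irr(S)=3$; the case $g=6$ is due to \cite{Mor}.

Let $g=5$ or $g\ge7$, and suppose that $S$ has a map of degree three to $\PP^2$. Proposition~\ref{prop:list} gives $g\le63$, which proves the last statement of the theorem. If $S$ is very general, then $\mu\ge19$ by Lemma~\ref{lem:19} and $\mu\le18$ by Proposition~\ref{prop:18}. So there is no such map, and $\irr(S)\ge4$. Finally, a general K3 surface of genus at most~14 has $\irr(S)\le4$ by \cite{MR}.
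\end{proof}

\end{document}
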